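# Reasonable bounds for squares and all four-point patterns in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $[N]^2$ with no axis-parallel square has density $O((\log\log\log\log\log N)^{-c})$. We prove a similar bound, with at most seven logarithms, for every four-point pattern in $\mathbb Z^2$. These are the first bounds with a fixed number of iterated logarithms for any non-collinear four-point pattern in the multidimensional Szemerédi theorem over the integers. The main ingredient is a local inverse theorem for the uniformity norm in three coplanar directions.

## 1. Introduction

For a finite set $P\subset\mathbb Z^2$, let $r_P(N)$ be the largest density of a subset of $[N]^2$ containing no copy $z+dP$ with $z\in\mathbb Z^2$ and $d$ a positive integer. Furstenberg and Katznelson [FK] proved that $r_P(N)\to0$. Gowers asked for *reasonable* bounds, meaning a saving of a fixed iterate of the logarithm; see [G1, Pe1].

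**Previous results.** For collinear patterns, reasonable bounds are due to Gowers [G1], and quasipolynomial bounds have recently been announced [O]. For corners, and hence non-collinear three-point patterns, they are due to Shkredov [Shk]. Jaber, Lovett and Ostuni [JLO], and independently Milićević [M2], applied the Kelley–Meka method [KM] to skew corners. Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS] then obtained quasipolynomial bounds for corners.

The next case is four points. Its best-known instance is the square
$$(x,y),\quad(x+d,y),\quad(x,y+d),\quad(x+d,y+d).$$
Here the known bounds come from hypergraph regularity [So, G2, NRS] and are of inverse Ackermann type. Shelah [She] has recently announced a primitive recursive bound for the density Hales–Jewett theorem. None of these bounds is reasonable. Reasonable bounds are known for two related problems: L-shapes in $\mathbb F_p^n\times\mathbb F_p^n$, by Peluse [Pe1], and squares of arbitrary orientation, by Prendiville [Pr1].

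Write $\log_k$ and $\exp_k$ for the $k$-fold iterates.

**Theorem 1.** *Let $P\subset\mathbb Z^2$ have four points. There is $c=c(P)>0$ such that, for all large $N$,*
$$r_P(N)\ll_P(\log_7N)^{-c}.$$
*If no three points of $P$ are collinear, in particular if $P$ is a square, then $r_P(N)\ll_P(\log_5N)^{-c}$.*

The obstacle has been the directional norm
$$\|f\|_\bullet^8=\mathbb E_{z,a,b,c}\,\Delta_{(a,0)}\Delta_{(0,b)}\Delta_{(c,c)}f(z),\qquad \Delta_hf(z)=f(z)\overline{f(z+h)}.$$
Austin [A] studied the extremal and near-extremal cases of such norms by cohomological methods. Milićević [M1] proved inverse theorems for a different family of directional norms. An inverse theorem for $\|\cdot\|_\bullet$ is asked for, in the finite field model, in [Pe2, Problem 4.5].

We prove an inverse theorem over cyclic groups. Like Gowers's theorem in [G1], it is local: it gives correlation on long subgrids. Put
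$$\|g\|_{\triangle,R}=\sup_{|\psi_1|,|\psi_2|,|\psi_3|\le1}\big|\mathbb E_{m,n\in[R]}\,g(m,n)\psi_1(m)\psi_2(n)\psi_3(m-n)\big|.$$

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le1/2$, $N\ge\exp_4(\varepsilon^{-C})$ and $G=\mathbb Z/N\mathbb Z$. Suppose that $f,g_1,g_2,g_3:G^2\to\mathbb C$ are $1$-bounded and*
$$\big|\mathbb E_{u,v,w\in G}\,f(u-w,v-w)\,g_1(v,w)\,g_2(u,w)\,g_3(u,v)\big|\ge\varepsilon.\tag{1}$$
*Then there are positive integers $t,R$ with $tR\le N$ and $R\ge N^{1/\exp_3(\varepsilon^{-C})}$ such that*
$$\mathbb E_{z\in G^2}\|f(z+t\,\cdot)\|_{\triangle,R}\ge\exp(-\varepsilon^{-C}).$$

The norm $\|f\|_\bullet$ is the box norm of $(u,v,w)\mapsto f(u-w,v-w)$. Fixing one vertex of the box shows that $\|f\|_\bullet^8\ge\varepsilon$ implies (1).

**Method.** The main new idea is to choose an extremal dual function $H$ of $f$. Extremality and polarization force many diagonal derivatives $H(u,v)\overline{H(u+n,v+n)}$ to be close to rank one in cut norm. The rank-one factors give a circle-valued function that approximately satisfies the $2$-cocycle identity almost everywhere on a long progression. Such a function is close to a coboundary, and this yields the correlation.

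Several ingredients are borrowed. The penalized extremal choice is in the spirit of spreadness [KM, JLO], and the sampling is in the spirit of Croot and Sisask [CS]. Lemma 3 adapts Kazhdan's averaging argument [K]. The deduction of Theorem 1 uses pseudorandomization as in [Shk], a product model like Mandache's [Ma], and Green's dense models [Gr].

### Conventions and quoted results

Constants $C,c>0$ may change from line to line. They are absolute in Sections 2–3 and may depend on $P$ in Sections 4–5. A constant in a largeness hypothesis on $N$ or $L$ is chosen after the others. We write $e(x)=e^{2\pi ix}$ and $\mathbb T=\mathbb R/\mathbb Z$. Inner products are linear in the first variable. For an interval $I$, the normalized Gowers norm is $\|g\|_{U^s(I)}=\|g1_I\|_{U^s(\mathbb Z)}/\|1_I\|_{U^s(\mathbb Z)}$.

The following results are used only in Sections 4–5.

**(G)** *Gowers's local inverse theorem* ([G1], in the form stated in [Pr2, §2]). Let $g:I\to[-1,1]$ satisfy $\|g\|_{U^s(I)}\ge\delta$. Then $I$ has a partition into progressions $J$, of average length at least $c\delta^C|I|^{c\delta^C}$, with $\sum_J|\sum_{n\in J}g(n)|\ge c\delta^C|I|$. The constants depend only on $s$.

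**(N)** *The generalized von Neumann inequality* (see [GW], and embed in $\mathbb Z/p\mathbb Z$ with $p\asymp L$). Fix at most $24$ pairwise non-proportional linear forms $\phi_i$ that generate the lattice of integer forms on $\mathbb Z^n$. Let $g_i$ be $1$-bounded and supported on intervals $I_i\subset[-CL,CL]$. Then
$$\Big|\sum_{x\in\mathbb Z^n}\prod_ig_i(\phi_i(x))\Big|\ll L^n\min_i\|g_i\|_{U^{24}(I_i)}.$$

**(R)** *Roth's theorem with a logarithmic bound* ([B], with Varnavides averaging). Fix distinct integers $k_1,k_2,k_3$. If $p$ is a large prime, $0<\beta\le1/2$, and $g:\mathbb Z/p\mathbb Z\to[0,1]$ has mean at least $\beta$, then $\mathbb E_{x,d}\prod_jg(x+k_jd)\ge\exp(-\beta^{-C})$.

## 2. Two lemmas

For $\theta:\mathbb Z^3\to\mathbb T$, put
$$\partial\theta(n_0,n_1,n_2,n_3)=\theta(n_1,n_2,n_3)-\theta(n_0,n_2,n_3)+\theta(n_0,n_1,n_3)-\theta(n_0,n_1,n_2).$$

**Lemma 3.** *Suppose that $\theta$ is invariant under translation by $(1,1,1)$, and that $\|\partial\theta(0,n_1,n_2,n_3)\|_{\mathbb T}$ has mean at most $\delta$ over $|n_i|\le100R$. Then there are $x,y\in[R]$ and $\psi_1,\psi_2,\psi_3:\mathbb Z\to\mathbb T$ with*
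$$\mathbb E_{i,j\in[R]}\|\theta(0,x+i,y+j)-\psi_1(i)-\psi_2(j)-\psi_3(i-j)\|_{\mathbb T}\ll\delta.$$

*Proof.* We may assume that $\delta$ is small. Write $\sim$ for equality up to mean error $O(\delta)$ over the indicated variables. Let $g(u,v)=\theta(0,u,v)$. For every fixed $0\le n\le10R$, the hypothesis gives $\partial\theta(-n,p,u,v)\sim0$ over $p,u,v\in[20R]$. That is,
$$g(u+n,v+n)\sim\theta(p,u,v)+\theta(-n,p,v)-\theta(-n,p,u).$$
Subtract the case $n=0$ and fix a suitable $p$. This gives functions $a_n$ with
$$g(u+n,v+n)-g(u,v)\sim a_n(u)-a_n(v)\qquad(u,v\in[20R]).\tag{2}$$
Compare (2) for $m$, $n$ and $m+n\le10R$, and fix a suitable $v$. We obtain constants $\vartheta(m,n)$ with
$$a_m(u)+a_n(u+m)-a_{m+n}(u)\sim\vartheta(m,n)\qquad(u\in[10R]).$$
Expanding $a_{l+m+n}(u)$ in two ways, for $u\in[R]$, shows that
$$\vartheta(l,m)+\vartheta(l+m,n)-\vartheta(l,m+n)-\vartheta(m,n)$$
has a real representative $\omega(l,m,n)=O(\delta)$. This holds for *every* positive triple with $l+m+n\le9R$. For $l+m+n+p\le9R$ we have
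$$\omega(m,n,p)-\omega(l+m,n,p)+\omega(l,m+n,p)-\omega(l,m,n+p)+\omega(l,m,n)=0,$$
because the left side is small and vanishes modulo $1$.

Take $n=1$ and average over $p\in[R]$. With $\vartheta'(l,m)=\vartheta(l,m)-\mathbb E_{p\in[R]}\omega(l,m,p)$, we get
$$\vartheta'(l,m+1)=\vartheta'(l,m)+\vartheta'(l+m,1)-\vartheta'(m,1)+O(\delta/R)\qquad(l,m\in[R]).$$
Let $\psi(n)=\sum_{j=1}^{n-1}\vartheta'(j,1)$. Induction on $m$ gives $\vartheta'(l,m)=\psi(l+m)-\psi(l)-\psi(m)+O(m\delta/R)$. Replace $a_n$ by $a_n+\psi(n)$. Then (2) still holds, and $a_l(x)+a_m(x+l)\sim a_{l+m}(x)$ over $x\in[R]$, for all $l,m\in[R]$.

Finally, fix $i,j\in[R]$ and put $m=R+1-j$. Over $x,y\in[R]$ we have
$$g(x+i,y+j)\sim\big[g(x+i+m,y+R+1)-a_{i+m}(x)\big]+a_i(x)+a_m(y+j).$$
For fixed $x,y$, the three terms depend only on $i-j$, on $i$ and on $j$, respectively. Average over $i,j$ and choose $x,y$. ∎

**Lemma 4.** *Let $0<\eta\le1/2$, $0<\sigma_0\le\eta^{1/\eta}$ and $N\ge\exp_2(\sigma_0^{-C})$. Let $S_0\subset[N]$ have density at least $\sigma_0$, and let $(\xi_s)_{s\in S_0}$ lie in the unit ball of a Hilbert space. Then there are a progression $J\subset[N]$, of step $t$ and length at least $N^{\exp(-\sigma_0^{-C})}$, and a nonempty set $S\subset S_0\cap J$, of density $\sigma$ in $J$, with the following properties.*

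1. *For all but a proportion $O(\sigma_0)$ of the integer triples with $|n_i|\le|J|/10$, at least $\sigma^4|J|/4$ values of $s$ satisfy $s,s+n_1t,s+n_2t,s+n_3t\in S$.*
2. *With $\bar\xi=\mathbb E_{s\in S}\xi_s$, every vector $\zeta$ satisfies $\mathbb E_{s\in S}|\langle\xi_s-\bar\xi,\zeta\rangle|\ll\sqrt\eta\,\|\zeta\|$.*

*Proof.* Start with $J=[N]$ and $S=S_0$. We maintain a number $\kappa\ge0$ and a vector $\zeta_0$ in the unit ball, both initially zero, such that $\operatorname{Re}\langle\xi_s,\zeta_0\rangle\ge\kappa$ on $S$. Put $\gamma=\sigma_0^{20}$. Make the following moves for as long as possible.

- If $|\sum_{n\in J}(1_S(n)-\sigma)e(\theta n)|>\gamma|J|$ for some $\theta$, use Roth's density increment. It gives a subprogression of length at least $|J|^{1/3}$ on which the density is at least $\sigma+c\gamma$. Restrict to it.
- If some $\zeta$ in the unit ball has $\operatorname{Re}\langle\xi_s,\zeta\rangle\ge\kappa+\eta$ on a proportion at least $\eta$ of $S$, pass to that subset. Replace $(\kappa,\zeta_0)$ by $(\kappa+\eta,\zeta)$.

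The second move occurs at most $1/\eta$ times. Hence $\sigma\ge\sigma_0^2$ throughout, and there are at most $\sigma_0^{-C}$ moves in all.

For part 1, identify $J$ with an interval. For real $1$-bounded functions $f_i$ supported on $J$,
$$\sum_{n\in\mathbb Z^3}\Big(\sum_sf_0(s)\prod_{i=1}^3f_i(s+n_i)\Big)^2=\sum_d\prod_{i=0}^3\sum_sf_i(s)f_i(s+d).$$
If some $f_i$ is $1_S-\sigma1_J$, this is $O(\gamma|J|^5)$ by Cauchy–Schwarz and Parseval. Replace $1_S$ by $\sigma1_J$ one factor at a time. The main term is at least $\sigma^4|J|/2$, so the exceptional proportion is $O(\gamma\sigma^{-8})=O(\sigma_0)$.

For part 2, let $\|\zeta\|=1$ and put $\zeta_\pm=\zeta_0\pm\sqrt\eta\,\zeta$. Then $\|\zeta_\pm\|\le1\pm\sqrt\eta\operatorname{Re}\langle\zeta_0,\zeta\rangle+\eta/2$. Outside a proportion $2\eta$ of $S$, we have $\operatorname{Re}\langle\xi_s,\zeta_\pm\rangle\le(\kappa+\eta)\|\zeta_\pm\|$ for both signs. For these $s$,
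$$\operatorname{Re}\langle\xi_s,\zeta\rangle=\kappa\operatorname{Re}\langle\zeta_0,\zeta\rangle+O(\sqrt\eta).$$
The main term does not depend on $s$. Applying this also to $i\zeta$ proves part 2. ∎

## 3. Proof of the inverse theorem

We may assume that $\varepsilon$ is smaller than a suitable absolute constant. Put
$$\eta=1/\lceil\varepsilon^{-C_0}\rceil,\qquad k=\eta^{-2},\qquad F(u,v,w)=f(u-w,v-w).$$
The absolute constant $C_0$ is chosen last, and the constants $C,c$ in this section do not depend on it. A quantity is *moderate* if it is at most $\exp(\eta^{-C})$. It is *negligible* if it is at most $\varepsilon^{-C}\eta^c$. We write $\approx$ for equality up to a negligible error. Unmarked norms are Hilbert space norms.

### Step 1. An extremal choice

At first, $u,v,w$ carry the uniform probability measure $\mu$. For a function $h(u,v)$, let $r_h(w)$ be the operator norm of the kernel $F(\cdot,\cdot,w)\bar h$:
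$$r_h(w)=\max_{\|x\|=\|y\|=1}\Big|\iint F(u,v,w)\overline{h(u,v)}\,x(u)y(v)\,du\,dv\Big|.$$
Let $K_1(h)=\max_u\|h(u,\cdot)\|$ and $K_2(h)=\max_v\|h(\cdot,v)\|$. Over all $h$ with $\|h\|=1$ and all nonempty $W\subset G$, maximize
$$\mu(W)^{1/(2k)}\,\big(K_1(h)K_2(h)\big)^{-\eta}\,\min_{w\in W}r_h(w).$$
By (1), the set $\{r_{\bar g_3}\ge\varepsilon/2\}$ has measure at least $\varepsilon/2$. Taking $h=\bar g_3/\|g_3\|$ shows that the maximum is at least $\varepsilon/4$.

Let $(h_*,W)$ be a maximizer, and put $\beta=\mu(W)$, $K_i=K_i(h_*)$ and $\rho=\min_Wr_{h_*}$. Each of the three factors above is at most $1$, so each is at least $\varepsilon/4$. In particular, $\varepsilon/4\le\rho\le1$, and $1/\beta,K_1,K_2$ are moderate.

From now on, use the measures $du=K_1^2\mu$ and $dv=K_2^2\mu$. Points have measure at most $1$, since $K_i^2\le N$. Under this change, the map $h\mapsto h/(K_1K_2)$ preserves $\|h\|$ and $r_h$, and divides $K_i(h)$ by $K_i$. So we may take $K_1(h_*)=K_2(h_*)=1$. Maximality now says that, for all $\kappa>0$,
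$$\|h\|=1,\quad K_1(h)K_2(h)\le K\quad\Longrightarrow\quad\mu\{r_h\ge\kappa\}\le\beta(\rho K^\eta/\kappa)^{2k}.\tag{3}$$

For $w\in W$, choose unit vectors $x_w,y_w$ attaining $r_{h_*}(w)$, with the integral positive. The singular vector equations and Cauchy–Schwarz give $|x_w|,|y_w|\le1/\rho$ pointwise. Define
$$H(u,v)=\mathbb E_{w\in W}F(u,v,w)x_w(u)y_w(v),\qquad H_s(u,v)=H(u+s,v+s).\tag{4}$$
Then $|H|\le\rho^{-2}$ and $\rho\le\langle H,h_*\rangle\le\|H\|\le1$.

### Step 2. Sampling

Choose $w_1,\dots,w_D\in G$ independently and uniformly, and give $[D]$ the uniform probability measure. For functions $a(u,i)$ and $b(v,i)$, write $a_u=a(u,\cdot)$ and $b_v=b(v,\cdot)$, and define
$$B(a,b)(u,v)=\mathbb E_{i\in[D]}F(u,v,w_i)a(u,i)b(v,i).$$
Thus $|B(a,b)(u,v)|\le\|a_u\|\|b_v\|$. For $s\in G$, put
$$a^s(u,i)=\beta^{-1/2}1_W(w_i+s)\,x_{w_i+s}(u+s),\qquad b^s(v,i)=\beta^{-1/2}1_W(w_i+s)\,y_{w_i+s}(v+s).$$
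Since $F$ is invariant under diagonal translation, $B(a^s,b^s)$ has expectation $H_s$.

Let $\phi_h(w)=\operatorname{tr}\big((MM^*)^k\big)$, where $M$ has kernel $F(\cdot,\cdot,w)\bar h$. If $\|h\|=1$, then $r_h^{2k}\le\phi_h\le r_h^{2k-2}$. For some moderate $D$, we can fix a sample with the following properties.

- **(S1)** Every $h$ with $|h|\le\eta^{-3}$ satisfies $\mathbb E_i\phi_h(w_i)\le\mathbb E_w\phi_h(w)+\beta\varepsilon^{4k}$.
- **(S2)** At least half of all $s\in G$ satisfy $\|B(a^s,b^s)-H_s\|\le\eta^2$ and $|\beta^{-1}\mathbb E_i1_W(w_i+s)-1|\le\eta^2$.

For (S1), expand the trace. It is the integral of $2k$ factors $h$ or $\bar h$ against
$$\Xi_w=\prod_{j\in\mathbb Z/k\mathbb Z}F(u_j,v_j,w)\overline{F(u_{j+1},v_j,w)}.$$
So the error is at most $\eta^{-6k}\|\mathbb E_i\Xi_{w_i}-\mathbb E_w\Xi_w\|_1$, uniformly in $h$. This has expectation at most $\eta^{-6k}(K_1K_2)^{2k}D^{-1/2}$. The errors in (S2) also have expectation at most a moderate multiple of $D^{-1/2}$, by the second moment. Markov's inequality gives both properties.

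For $s$ as in (S2), we have
$$\|a^s\|^2=1+O(\eta^2),\qquad\|a^s_u\|\le2/\rho,\qquad\|a^s(\cdot,i)\|\le\beta^{-1/2},$$
and the same for $b^s$. Call $a$ *tame* if $\|a_u\|\le4/\rho$ for all $u$ and $\|a(\cdot,i)\|\le\eta^{-1}\beta^{-1/2}$ for all $i$. Define tameness of $b$ in the same way.

**Lemma 5.** *If $a,b$ are tame and $\nu=\|a\|\|b\|\le1/\eta$, then $\|B(a,b)\|\le\varepsilon^{-C\eta}\rho\,\nu^{1-\eta}+\eta^2$.*

*Proof.* Let $\tau=\|B(a,b)\|\le\nu$. We may assume that $\tau\ge\eta^2$ and $\tau\ge\rho\nu^{1-\eta}\ge\rho\nu/2$. The unit vector $h=B(a,b)/\tau$ satisfies $|h|\le\eta^{-3}$ and
$$K_1(h)K_2(h)\le16\rho^{-2}\nu/\tau^2\le K:=64\rho^{-4}/\nu.$$
Put $Z=\rho K^\eta\ge\varepsilon^2$ and $Z_0=\beta^{1/(2k)}Z\ge\varepsilon^3/4$. By (3), $\mu\{r_h\ge\kappa\}\le\min(1,(Z_0/\kappa)^{2k})$. Integrating gives $\mathbb E_wr_h^{2k-2}\le kZ_0^{2k-2}$. By (S1), therefore,
$$\mathbb E_ir_h(w_i)^{2k}\le kZ_0^{-2}\beta Z^{2k}+\beta\varepsilon^{4k}\le\eta^{-3}\beta Z^{2k}.$$
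Let $p_i=\|a(\cdot,i)\|\|b(\cdot,i)\|$. Then $\mathbb E_ip_i\le\nu$, $p_i\le\eta^{-2}/\beta$, and $\tau=\langle B(a,b),h\rangle\le\mathbb E_ip_ir_h(w_i)$. Hölder's inequality and $\nu\ge\eta^2$ give
$$\tau^{2k}\le\nu^{2k-1}\,\mathbb E_ip_ir_h(w_i)^{2k}\le\eta^{-7}(\nu Z)^{2k}.$$
Since $\eta^{-7/(2k)}\le2^\eta$, we obtain $\tau\le(128\rho^{-4})^\eta\rho\nu^{1-\eta}$. ∎

Define the defect
$$q(a,b)=\rho^2\|a\|^2\|b\|^2-\|B(a,b)\|^2.$$
Lemma 5 and the inequality $\nu^{1-\eta}\le\nu+\eta$ show that, for a fixed $\Delta=C\eta\log(1/\varepsilon)$,
$$q(a,b)\ge-\Delta\rho^2\qquad\text{whenever $a,b$ are tame and }\|a\|,\|b\|\le3.\tag{5}$$

### Step 3. Many derivatives have rank one

We can write $\|B(a,b)\|^2=\int\mathbb E_{i,j}\,b(v,i)\overline{b(v,j)}\,\Gamma_a(v,i,j)\,dv$, where
$$\Gamma_a(v,i,j)=\int F(u,v,w_i)\overline{F(u,v,w_j)}\,a(u,i)\overline{a(u,j)}\,du.$$
For each $(i,j)$, the function $\Gamma_{a^s}(\cdot,i,j)$ is the image of a vector of moderate norm under an operator that does not depend on $s$ and has moderate Hilbert–Schmidt norm.

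An operator of Hilbert–Schmidt norm at most $K$ has at most $(K/\zeta)^2$ singular values above $\zeta\le K$. So the image of the unit ball is covered by $\exp(O((K/\zeta)^3))$ balls of radius $2\zeta$. Apply this to all $D^2$ pairs, with $1/\zeta$ a sufficiently large moderate quantity. By pigeonholing, there is a set $S_0\subset G$ of density at least $\sigma_0=1/\exp_2(\eta^{-C})$, whose elements satisfy (S2), such that
$$\|B(a^s,b^{s'})\|^2\ge\|B(a^{s'},b^{s'})\|^2-\eta^2\ge\rho^2-O(\eta^2)$$
for all $s,s'\in S_0$. Hence
$$q(a^s,b^{s'})\le C\eta^2\qquad(s,s'\in S_0).\tag{6}$$

Fix $s,s'\in S_0$ and unimodular functions $\varphi(u),\psi(v)$. By (5), the function
$$(\zeta,\zeta')\mapsto q(a^s+\zeta\varphi a^{s'},\ b^s+\zeta'\psi b^{s'})+\Delta\rho^2$$
is nonnegative on the torus $|\zeta|=|\zeta'|=1$. Note that $B(\varphi a,\psi b)=\varphi\psi B(a,b)$. The mean of the function is therefore $\Delta\rho^2$ plus four terms of the form (6), which is at most $2\Delta$. So all its Fourier coefficients have modulus at most $2\Delta$. The coefficient of $\overline{\zeta\zeta'}$ is
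$$\rho^2\langle a^s,\varphi a^{s'}\rangle\langle b^s,\psi b^{s'}\rangle-\langle B(a^s,b^s),\varphi\psi B(a^{s'},b^{s'})\rangle.$$

Put $X_{ss'}(u)=\langle a^s_u,a^{s'}_u\rangle$ and $Y_{ss'}(v)=\langle b^s_v,b^{s'}_v\rangle$. Both are bounded by $4/\rho^2$. Let $\|g\|_{\rm cut}$ be the supremum of $|\iint g\varphi\psi|$ over $1$-bounded $\varphi(u),\psi(v)$. By convexity, unimodular tests suffice. Using (S2), we have proved that
$$\|H_s\overline{H_{s'}}-\rho^2X_{ss'}\otimes Y_{ss'}\|_{\rm cut}\le3\Delta\qquad(s,s'\in S_0).\tag{7}$$

### Step 4. The rank-one factors are not small

Let $\Pi^s(u)$ be the positive operator $\xi\mapsto\langle\xi,a^s_u\rangle a^s_u$ on $L^2[D]$. Regard $\Pi^s$ as a vector in the Hilbert space with inner product $\int\operatorname{tr}(S(u)T(u)^*)\,du$. Then $\|\Pi^s\|\le3/\rho$. We claim that some $\Omega$ satisfies
$$\|\Omega\|\le\varepsilon^{-C},\qquad\langle\Pi^s,\Omega\rangle\ge\rho^2/2\quad\text{for all }s\in S_0.\tag{8}$$

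Fix $s'\in S_0$ and put $b=b^{s'}$. Define $T_u:L^2[D]\to L^2(dv)$ by $B(a,b)(u,\cdot)=T_ua_u$. Its Hilbert–Schmidt norm is at most $\|b\|$. Let
$$E=\{u:\|T_u\|_{\rm op}^2\ge(1-8\Delta)\rho^2\|b\|^2\}.$$

We first bound the measure of $E$. Suppose that $E'\subset E$ has measure between $1$ and $1/\eta$. Let $a_u$ be a top unit singular vector of $T_u$ for $u\in E'$, and zero otherwise. Then
$$|a(u,i)|\le\|b(\cdot,i)\|/\|T_u\|_{\rm op}\le2\beta^{-1/2}/\rho\qquad(u\in E'),$$
so $a$ is tame. With $\nu=\|a\|\|b\|$, Lemma 5 gives
$$\sqrt{1-8\Delta}\,\rho\nu\le\varepsilon^{-C\eta}\rho\nu^{1-\eta}+\eta^2.$$
Thus $\nu^\eta\le\varepsilon^{-C\eta}$, and $E'$ has measure at most $\varepsilon^{-C}$. Points have measure at most $1$, and $1/\eta$ is much larger than $\varepsilon^{-C}$. It follows that $E$ itself has measure at most $\varepsilon^{-C}$.

Now let $s\in S_0$. We have $q(a^s,b)=q(1_Ea^s,b)+q(1_{E^c}a^s,b)$. By (5) and (6),
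$$8\Delta\rho^2\|1_{E^c}a^s\|^2\|b\|^2\le q(1_{E^c}a^s,b)\le2\Delta\rho^2.$$
So $E^c$ contributes at most $\rho^2/4$ to $\|B(a^s,b)\|^2$, and $\int_E\|T_ua^s_u\|^2du\ge\rho^2/2$. This proves (8), with $\Omega(u)=1_E(u)T_u^*T_u$. By symmetry, the same claim holds for the operators $\Sigma^s(v)$ defined from $b^s_v$.

### Step 5. An approximate cocycle

Identify $G$ with $[N]$, and apply Lemma 4 to $\xi_s=(\rho/6)(\Pi^s,\Sigma^s)$. This gives $J,t,S$. Put $R=\lfloor|J|/1000\rfloor$. Let $\bar\Pi,\bar\Sigma$ be the means over $S$, and let $\Theta=\int\operatorname{tr}\bar\Pi(u)^3\,du$. By (8), $\|\bar\Pi\|,\|\bar\Sigma\|\ge\varepsilon^C$. By positivity and Cauchy–Schwarz,
$$\Theta\ge\|\bar\Pi\|^4\Big/\int\operatorname{tr}\bar\Pi(u)\,du\ge\varepsilon^C.$$

For independent uniform $s_0,s_1,s_2\in S$, consider the approximations
$$\|X_{s_0s_1}\|^2=\langle\Pi^{s_0},\Pi^{s_1}\rangle\approx\|\bar\Pi\|^2,\qquad\|Y_{s_0s_1}\|^2\approx\|\bar\Sigma\|^2,\tag{9}$$
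$$\int X_{s_0s_1}X_{s_1s_2}\overline{X_{s_0s_2}}\,du=\int\operatorname{tr}(\Pi^{s_2}\Pi^{s_1}\Pi^{s_0})\,du\approx\Theta.\tag{10}$$
Replace the operators by their means one at a time. Part 2 of Lemma 4 shows that the expected errors are at most $\varepsilon^{-C}\sqrt\eta$.

Call a pair *typical* if (9) holds with error at most $\eta^{1/4}$. Call a quadruple typical if (9) and (10) hold with this error for all its pairs and triples. All but a negligible proportion of $S^4$ is typical. By part 1 of Lemma 4, all but a negligible proportion of the triples with $|n_i|\le100R$ therefore arise from a typical quadruple $(s,s+n_1t,s+n_2t,s+n_3t)$.

For each integer $n$, choose a typical pair with $s'-s=nt$, and put $U_n=X_{ss'}(\cdot-s)$ and $V_n=Y_{ss'}(\cdot-s)$. If there is no such pair, put $U_n=V_n=0$. When the pair exists, (7) gives
$$\|H\overline{H_{nt}}-\rho^2U_n\otimes V_n\|_{\rm cut}\le3\Delta.\tag{11}$$

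Let $\tilde U,\tilde V$ be defined in the same way from any other typical pair $(s,s')$ with difference $nt$. They also satisfy (11). Testing both estimates against $\overline{U_n}\otimes\overline{V_n}$ gives
$$\langle\tilde U,U_n\rangle\langle\tilde V,V_n\rangle\approx\|U_n\|^2\|V_n\|^2.$$
By (9), $\|\tilde U\|\approx\|U_n\|\ge\varepsilon^C$ and $\|\tilde V\|\approx\|V_n\|\ge\varepsilon^C$. So Cauchy–Schwarz is nearly an equality. Hence there is $\omega(s,s')\in\mathbb T$ with
$$\|U_n-e(\omega(s,s'))X_{ss'}(\cdot-s)\|\approx0.\tag{12}$$

Define the translation-invariant function
$$\lambda(n_0,n_1,n_2)=\int U_{n_1-n_0}(u+n_0t)\,U_{n_2-n_1}(u+n_1t)\,\overline{U_{n_2-n_0}(u+n_0t)}\,du.$$
It is bounded by $\varepsilon^{-C}$. Write $\lambda=|\lambda|e(\theta)$, with $\theta=0$ where $\lambda=0$. If $(s_i)=(s+n_it)_{i=0}^3$ is typical, then (10) and (12) give
$$\lambda(n_i,n_j,n_l)\approx\Theta\,e\big(\omega(s_i,s_j)+\omega(s_j,s_l)-\omega(s_i,s_l)\big)\qquad(i<j<l).$$
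Thus $|\lambda(n_0,n_1,n_2)|\approx\Theta$ and $\partial\theta(n_0,n_1,n_2,n_3)\approx0$.

Lemma 3 now applies with negligible $\delta$. It gives intervals $I,I'\subset[2R]$ of length $R$ and a unimodular function $\Psi(m,n)=\psi_1(m)\psi_2(n)\psi_3(m-n)$ such that
$$\mathbb E_{m\in I,n\in I'}|\lambda(0,m,n)-\Theta\Psi(m,n)|\approx0.\tag{13}$$

### Step 6. The correlation

For all but a negligible proportion of $n\in I'$, and for every $m$, (9) and (11) give
$$\iint H(u,v)\,\overline{H(u+nt,v+nt)\,U_m(u)\,U_{n-m}(u+mt)\,V_n(v)}\,du\,dv\approx\rho^2\|\bar\Sigma\|^2\,\overline{\lambda(0,m,n)}.$$
Both sides are always bounded by $\varepsilon^{-C}$. Multiply by $\Psi(m,n)$ and average over $I\times I'$. By (13), the result has modulus at least $\varepsilon^C$, provided $C_0$ is large enough.

Substitute $u=x-mt$ and $v=y-nt$. The integrand becomes
$$H(x-mt,y-nt)\,\Psi(m,n)\,\overline{H(x+(n-m)t,y)\,U_m(x-mt)\,U_{n-m}(x)\,V_n(y-nt)}.$$
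For fixed $x,y$, everything after the first factor is a product of functions of $m$, of $n$ and of $m-n$, each bounded by $\varepsilon^{-C}$. The total measure is $(K_1K_2)^2$, so
$$\mathbb E_{z\in G^2}\|H(z+t\,\cdot)\|_{\triangle,R}\ge\varepsilon^C(K_1K_2)^{-2}.$$
By (4) and the triangle inequality, the left side is at most $\rho^{-2}\,\mathbb E_z\|f(z+t\,\cdot)\|_{\triangle,R}$. Finally, $K_1K_2$ is moderate, $tR\le N$, and $R\ge N^{1/\exp_3(\eta^{-C})}$. This proves Theorem 2. ∎

## 4. A regularity lemma

### Reductions and notation

For collinear $P$, Theorem 1 follows by applying Gowers's bound in Szemerédi's theorem [G1] to a line on which the set is dense. Assume from now on that $P=\{p_0,p_1,p_2,p_3\}$ is not collinear.

It suffices to find copies with $d\ne0$. Indeed, if $A$ has density $\alpha$, then some centrally symmetric set $A\cap(z-A)$ has density at least $\alpha^2/4$.

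Call $p_i$ *exposed* if the three vectors $p_j-p_i$ are pairwise non-parallel. If no three points are collinear, all four are exposed. Otherwise exactly one is. We may assume that:

- $p_0=0$ is exposed;
- $p_1$ and $p_2$ lie on the two coordinate axes;
- the coordinates of the points of $P$ have greatest common divisor $1$.

To arrange this, apply a nonsingular integer matrix to $P$ and $A$. Then restrict $A$ to a residue class modulo the common divisor and rescale. The density and the side length change by constant factors.

Let $\ell_1,\dots,\ell_r$ be primitive integer forms, one vanishing on each direction $p_j-p_i$ with $p_i$ exposed. Then $r\le6$, and the list includes both coordinate forms. For functions on $[L]^2$, extended by zero, put
$$\Lambda(f_0,f_1,f_2,f_3)=L^{-3}\sum_{z\in\mathbb Z^2,\,d\in\mathbb Z}\ \prod_{i=0}^3f_i(z+dp_i).$$

A *grid* of side $R$ is a set $z+q[R]^2$. An *$R$-tiling* of $[L]^2$ is a family of disjoint subgrids, each of side at least $R$, covering all but a proportion at most $1/R$. In averages over a tiling, the tile $Q$ has weight $|Q|/L^2$. Let $\operatorname{cor}(f,Q)$ be the supremum of $|\mathbb E_Qf\psi_1\psi_2\psi_3|$, where $\psi_1,\psi_2,\psi_3$ are $1$-bounded functions of three distinct forms $\ell_j$.

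**Lemma 6.** *Let $\varepsilon\le1/2$ and $L\ge\exp_4(\varepsilon^{-C})$. Suppose that $p_i$ is exposed and that $|\Lambda(f_0,\dots,f_3)|\ge\varepsilon$ for some $1$-bounded functions. Then there is an $L^{1/\exp_3(\varepsilon^{-C})}$-tiling on which $\operatorname{cor}(f_i,Q)$ has average at least $\exp(-\varepsilon^{-C})$.*

*Proof.* Let $v_1,v_2,v_3$ be the vectors $p_j-p_i$. Choose nonzero integers $n_j$ with $\sum n_jv_j=0$, and put $T(x,y)=xn_1v_1+yn_2v_2$. Reduce modulo a prime $N\asymp L$ with $N/L$ large. By the divisor condition, this creates no new copies of $P$ in $[L]^2$. So
$$\Big|\mathbb E_{z,d}\,f_i(z)\prod_{j\ne i}f_j(z+d(p_j-p_i))\Big|\gg\varepsilon.$$
Substitute $z=un_1v_1+vn_2v_2+wn_3v_3=T(u-w,v-w)$ and $d=d_0-un_1-vn_2-wn_3$. The points $z+dv_1$, $z+dv_2$, $z+dv_3$ do not depend on $u$, $v$, $w$, respectively. For a suitable $d_0$, Theorem 2 therefore applies to $f_i\circ T$. It gives $t,R$ and an average correlation $\gamma\ge\exp(-\varepsilon^{-C})$.

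Put $R'=\lfloor\sqrt R\rfloor$ and $q=t|\det T|$. Up to an error $O(1/R')$, a bounded average over $[R]^2$ is an average of averages over translates of $T^{-1}(|\det T|\,[R']^2)\subset\mathbb Z^2$. Under $T$, the forms $m$, $n$, $m-n$ correspond to forms vanishing on $v_2$, $v_1$, $v_3$. Hence
$$\mathbb E_{z\bmod N}\operatorname{cor}(f_i,z+q[R']^2)\ge\gamma-O(1/R').$$
These grids have diameter $O(L/R')$, so those crossing the boundary of $[L]^2$ contribute $O(1/R')$. Take a random translate of a periodic tiling of $\mathbb Z^2$ by such grids, and keep the tiles inside $[L]^2$. Some translate gives a $\sqrt{R'}$-tiling with average correlation at least $\gamma/2$. ∎

Let $I_j$ be the smallest interval containing $\ell_j([L]^2)$.

**Lemma 7.** *Let $\delta\le1/2$ and $L\ge\exp(\delta^{-C})$. If $g:I_j\to[-1,1]$ has $\|g\|_{U^{24}(I_j)}\ge\delta$, then there is an $L^{\delta^C}$-tiling on which $|\mathbb E_Q\,g\circ\ell_j|$ has average at least $\delta^C$.*

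*Proof.* By (G), we can partition $I_j$ into progressions $J$ of average length at least $R^4$, where $R=\lfloor L^{\delta^C}\rfloor$, with $\sum_J|\sum_Jg|\ge\delta^CL$. Discard those shorter than $R^3$, losing $O(L/R)$ points. Cut the rest into pieces of length between $R^2$ and $2R^2$. Each piece has diameter $O(L/R)$.

Let $\nu(n)=|\ell_j^{-1}(n)\cap[L]^2|$. This function varies by $O(L/R)$ on each piece. It is also at least $c\operatorname{dist}(n,\mathbb Z\setminus I_j)-O(1)$. Ignoring pieces close to the ends of $I_j$, we obtain
$$\sum_J\Big|\sum_{n\in J}g(n)\nu(n)\Big|\ge\delta^CL^2.$$

For each piece $J$, of step $q$, tile $\mathbb Z^2$ by translates of $q[R]^2$. Keep the tiles inside $[L]^2\cap\ell_j^{-1}(J)$. A point of this set is missed only if it is within $qR$ of the boundary of $[L]^2$, or if its image is among the first or last $O(R)$ terms of $J$. In total, $O(L^2/R)$ points are missed. The triangle inequality finishes the proof. ∎

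An *$M$-colouring* consists of maps $\chi_j:\mathbb Z\to[M]$ for $j\le r$. Put $\chi(z)=(\chi_j(\ell_jz))_{j\le r}$. Let $\pi_j$ be the distribution of $\chi_j(\ell_jz)$ for uniform $z\in[L]^2$. The colouring is *$\delta$-uniform* if
$$\|1_{\chi_j=a}-\pi_j(a)\|_{U^{24}(I_j)}\le\delta\qquad\text{for all }j\le r,\ a\in[M].$$
Given $A\subset[L]^2$, let $\Phi(\mathbf a)$ be the density of $A$ in the cell $[L]^2\cap\chi^{-1}(\mathbf a)$, or zero if the cell is empty. We identify any grid of side $L$ with $[L]^2$. This preserves copies of $P$ and the form of a colouring.

**Proposition 8.** *Let $0<\varepsilon\le\alpha\le1/2$, $M=\lceil\exp_2(\varepsilon^{-C})\rceil$, $0<\delta\le1/M$ and $N\ge\exp_2(\delta^{-C})$. Let $A\subset[N]^2$ have density at least $\alpha$. Then there is a subgrid of side $L\ge1/\delta$, with a $\delta$-uniform $M$-colouring, such that:*

1. *$A$ has density at least $\alpha^2/2$ in the subgrid;*
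2. *on the subgrid, $|\Lambda(f_0,\dots,f_3)|\le\varepsilon$ whenever all $f_j$ are $1$-bounded and $f_i=1_A-\Phi\circ\chi$ for some exposed $p_i$.*

*Proof.* For a coloured grid, define
$$\mathcal E=\mathbb E(\Phi\circ\chi)^2,\qquad\mathcal E'=r^{-1}\sum_{j,a}\pi_j(a)^2.$$
Both lie in $[0,1]$. Let $\gamma=\exp(-\varepsilon^{-C})$ be the correlation in Lemma 6, and put $\kappa=2^{-14}\gamma^2$. Start with $[N]^2$ and the constant colouring. We increase the potential $\mathcal E+\kappa\mathcal E'\le2$ by two kinds of move. When applying Pythagoras's theorem to an $R$-tiling, treat the uncovered points as singleton cells. They contribute at most $1/R$ to each energy.

Suppose that part 2 fails. Apply Lemma 6. Split each $\psi$ into four nonnegative parts and use convexity. At the cost of a factor $64$, the correlating functions on each tile become indicators. Refine the colouring on each tile by these indicators, at most doubling the number of colours. By Pythagoras, the average of $\mathcal E$ rises by at least $(\gamma/64)^2-1/R\ge3\kappa$. So the potential rises by at least $2\kappa$ on some tile. Pass to that tile.

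Suppose instead that the colouring is not $\delta$-uniform. Apply Lemma 7 to an offending function $1_{\chi_j=a}-\pi_j(a)$. The average of $\mathcal E'$ rises by at least $\delta^C-1/R$, and that of $\mathcal E$ falls by at most $1/R$. Since $\kappa\ge\delta$, the potential rises by at least $\delta^C$ on some tile. Pass to that tile.

There are at most $1/\kappa$ moves of the first kind, so at most $2^{1/\kappa}\le M$ colours are used. There are at most $\delta^{-C}$ moves in all. Each replaces the side $L$ by at least $L^{\exp(-\delta^{-C})}$. The hypothesis on $N$ therefore keeps $L$ and $R$ large enough throughout. At the end, the density of $A$ is at least $\mathcal E\ge\alpha^2-\kappa$. ∎

## 5. Proof of Theorem 1

Let $A\subset[N]^2$ have density at least $\alpha$, where $\alpha\le1/2$, and put $\alpha_0=\alpha^2/4$. Choose parameters from left to right as follows, with each constant large in terms of the preceding ones. Here $M$ is the value given by Proposition 8.

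| | $\tau$ | $\varepsilon$ | $\delta$ | sufficient $N$ |
|---|---|---|---|---|
| No three collinear | $\alpha_0^4/8$ | $\exp(-\tau^{-C})$ | $M^{-30}$ | $\exp_5(\alpha^{-C})$ |
| Three collinear | $\exp(-\alpha^{-C})$ | $\exp(-\tau^{-C})$ | $\exp(-M^C)$ | $\exp_7(\alpha^{-C})$ |

For $N$ at least the value in the last column, Proposition 8 applies. Pass to the resulting grid $[L]^2$. We will show that $\Lambda(1_A,1_A,1_A,1_A)\ge\varepsilon$. The terms with $d=0$ contribute at most $1/L<\varepsilon$, so this proves the theorem.

**Independence of colours.** Consider one of the following configurations, with $n=2,3,4$ integer parameters respectively:

- (a) a single point $z$;
- (b) the four points $z+dp_i$;
- (c) the points $z,\ z+x\mathbf e,\ z+y\mathbf e,\ z+(x+y)\mathbf e$, where $\mathbf e$ is a fixed primitive vector with all $\ell_j(\mathbf e)\ne0$.

Applying the $\ell_j$ to the points gives at most $24$ distinct forms, and they satisfy the hypotheses of (N). Prescribe the colours of any subset of these forms. Note that $1_{[L]^2}=\prod_j1_{I_j}\circ\ell_j$. Using (N), replace each $1_{\chi_j=a}1_{I_j}$ by $\pi_j(a)1_{I_j}$ in turn. Up to an error $O(\delta L^n)$, the number of configurations in $[L]^2$ with the prescribed colours is the total number of configurations times the product of the corresponding probabilities $\pi_j(a)$.

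In particular, with $\pi=\prod_j\pi_j$, (a) gives $\int\Phi\,d\pi\ge\alpha_0$.

**A box on which $\Phi$ is quasirandom.** There is a product set $X=\prod_jX_j$ with $\pi(X)\ge\exp(-C\tau^{-2})$, on which $\Phi$ has mean $\alpha'\ge\alpha_0$, such that
$$\Big|\mathbb E_{\mathbf a\sim\pi|X}(\Phi(\mathbf a)-\alpha')\prod_jg_j(a_j)\Big|\le\tau\qquad\text{for all }g_j:X_j\to[0,1].\tag{14}$$
To see this, start with $X=[M]^r$. If (14) fails, it fails for indicators. These split $X$ into $2^r$ boxes, over which the integrals of $\Phi-\alpha'$ sum to zero. So one box has relative measure at least $\tau/2^r$ and mean at least $\alpha'+\tau/2^r$. Pass to it. This can happen at most $2^r/\tau$ times.

### Case 1: no three points are collinear

All four points are exposed. By Proposition 8, we may replace each $1_A$ by $\Phi\circ\chi$, at total cost $4\varepsilon$.

Assign independent random colours, with the laws $\pi_j$, to the distinct forms $\ell_j(z+dp_i)$. Let $\mathbf a^i$ be the resulting colour vector at the $i$th point. There are $\gg L^3$ configurations in $[L]^2$, so (b) gives
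$$\Lambda(1_A,1_A,1_A,1_A)\ge c\,\mathbb E\prod_{i=0}^3\Phi(\mathbf a^i)-4\varepsilon-O(M^{24}\delta).$$
Condition on all four vectors lying in $X$. This event has probability at least $\pi(X)^4$, and the colours remain independent.

Any two of the vectors share exactly one colour variable. So if we fix all variables outside $\mathbf a^i$, each other factor becomes a function of one coordinate of $\mathbf a^i$. By (14), we may therefore replace the four factors by $\alpha'$, one at a time. This gives
$$\mathbb E\prod_i\Phi(\mathbf a^i)\ge\pi(X)^4(\alpha_0^4-4\tau)=\pi(X)^4\alpha_0^4/2.$$
Our choice of $\varepsilon$ and $\delta$ now gives $\Lambda(1_A,1_A,1_A,1_A)\ge\varepsilon$.

### Case 2: $p_1,p_2,p_3$ are collinear

Here $r=3$, and we number the forms so that $\ell_j(p_j)=0$. Write $p_j=p_1+k_j\mathbf e$ with $\mathbf e$ primitive and $k_1=0$. Our normalization of $P$ implies that $\gcd(k_2,k_3)=1$.

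By Proposition 8, it suffices to prove that $\Lambda(\Phi\circ\chi,1_A,1_A,1_A)\ge2\varepsilon$. Put $z_j=z+dp_j$. Then $\ell_j(z)=\ell_j(z_j)$, so the $j$th colour of $z$ is the $j$th colour of $z_j$. Also, $z\in[L]^2$ whenever $z_1,z_2\in[L]^2$. The count thus splits into nonnegative contributions from the $O(L)$ lines of direction $\mathbf e$ containing $z_1,z_2,z_3$.

Identify the intersection of each line with $[L]^2$ with an interval $I\subset\mathbb Z/p\mathbb Z$. Here $p\asymp L$ is a prime large enough that no new triples $(x+k_jd)_j$ arise. Call the line *good* if:

- for every $\mathbf a$, all normalized Fourier coefficients of $(1_{\chi=\mathbf a}-\pi(\mathbf a))1_I$ have modulus at most $\delta^{1/8}$; and
- it contains at least $c\alpha_0\pi(X)L$ points of $A\cap\chi^{-1}(X)$.

For each $\mathbf a$, (c) shows that the fourth powers of these Fourier coefficients sum to $O(\delta L)$ over all lines. So the first condition fails on $O(M^3\delta^{1/2}L)$ lines. Every other line has $O(\pi(X)L)$ points in $\chi^{-1}(X)$. By (a), $|A\cap\chi^{-1}(X)|\ge\alpha_0\pi(X)L^2/2$. Hence there are $\gg\alpha_0L$ good lines.

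Fix a good line. Let $f_{\mathbf a}$ be the indicator of $A\cap\chi^{-1}(\mathbf a)$ on it, and put $\gamma=M^{-20}$. There are at most $M^3\gamma^{-2}$ characters at which some $|\hat f_{\mathbf a}|\ge\gamma$. Let $B$ be the Bohr set on which all of them are within $\gamma$ of $1$. Its density is at least $\exp(-M^C)$. With $\mu_B$ its normalized indicator, the first condition and the choice of $\delta$ give
$$f_{\mathbf a}*\mu_B*\mu_B\le\pi(\mathbf a)+\delta^{1/8}p/|B|\le\pi(\mathbf a)+\gamma.$$
So $g_{\mathbf a}=\min(f_{\mathbf a}*\mu_B*\mu_B,\pi(\mathbf a))$ satisfies $\|\hat g_{\mathbf a}-\hat f_{\mathbf a}\|_\infty\le3\gamma$.

Three-point counts of bounded functions are controlled by their Fourier coefficients. The contribution of this line, divided by $p^2$, is therefore at least
$$\mathbb E_{x,d}\sum_{\mathbf a^1,\mathbf a^2,\mathbf a^3\in X}\Phi(a^1_1,a^2_2,a^3_3)\prod_{j=1}^3g_{\mathbf a^j}(x+k_jd)-O(M^9\gamma).$$
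For each $y\in X_j$ we have, pointwise,
$$0\le\sum_{\mathbf a\in X:\,a_j=y}g_{\mathbf a}\le\pi(X)\,\frac{\pi_j(y)}{\pi_j(X_j)}.$$
So (14) applies for each fixed $x,d$. With $g=\pi(X)^{-1}\sum_{\mathbf a\in X}g_{\mathbf a}$, the normalized contribution is at least
$$\pi(X)^3\Big(\alpha'\,\mathbb E_{x,d}\prod_jg(x+k_jd)-\tau\Big)-O(M^9\gamma).$$
The function $g$ takes values in $[0,1]$ and has mean $\gg\alpha_0$. By (R) and the choice of $\tau$, the last display is at least $\pi(X)^3\tau$. Summing over the good lines gives
$$\Lambda(\Phi\circ\chi,1_A,1_A,1_A)\ge c\alpha_0\pi(X)^3\tau\ge2\varepsilon.$$
This completes the proof of Theorem 1. ∎
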